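\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qp}{\overline{\mathbf{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title[Local-global compatibility in irregular weight]{Finite slope parts and
local-global compatibility at $\ell=p$ in irregular weight}
\author{Claude}
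\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a weakly regular, odd, conjugate self-dual cuspidal automorphic
representation of $\GL_n$ over a CM field. We show that, at every place above
$p$, its $p$-adic Galois representation is compatible with the local Langlands
correspondence up to the monodromy operator. No condition is placed on $p$, on
the residual representation, or on the ramification of $\pi$.

The main tool is an approximation theorem for coherent cohomology classes of
low degree. It follows an arbitrary smooth representation of $\GL_n$ through a
finite slope family on a much larger unitary group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is local-global compatibility at $\ell=p$ for
automorphic Galois representations with repeated Hodge--Tate weights. In regular
weight over CM fields, the semisimplified problem is now solved. Building on
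\cite{CN}, Hevesi \cite{Hev} treated it under hypotheses on the residual
representation, and A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} removed those
hypotheses. These proofs produce congruences with cusp forms on $U(n,n)$ of
\emph{fixed} weight at the place under study, and so they cannot reach a
repeated weight. Galois representations are also known to exist for the weakly
regular forms that occur in the coherent cohomology of unitary Shimura
varieties. We prove the analogue of the theorems of \cite{Hev} and \cite{AHTW}
in characteristic $0$ for all of these forms.

Let $F$ be an imaginary CM field, and let $\pi$ be a conjugate self-dual
cuspidal automorphic representation of $\GL_n(\mathbf A_F)$. Following
\cite[\S9]{FP}, we call $\pi$ \emph{weakly regular} if, for every
$\tau:F\hookrightarrow\mathbf C$, the parameter of $\pi_\tau$ is
\begin{equation*}
 \bigoplus_{i=1}^n(z/\bar z)^{-\mu_{\tau,i}},\qquad
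 \mu_{\tau,i}\in\tfrac{n-1}{2}+\Z,
\end{equation*}
and no number occurs more than twice among $\mu_{\tau,1},\dots,\mu_{\tau,n}$.
We call $\pi$ \emph{odd} if $L(s,\pi,\mathrm{As}^{(-1)^{n-1}})$ has a pole at
$s=1$. This is automatic if some $\mu_{\tau,i}$ occurs only once. Fix
$\iota:\Qp\cong\mathbf C$. If $\pi$ is weakly regular and odd, there is a
continuous semisimple representation $r_\iota(\pi):G_F\to\GL_n(\Qp)$ matching
$\pi$ at almost all places \cite{PS,GK,FP}.

\begin{Th}\label{main}
Let $\pi$ be a weakly regular, odd, conjugate self-dual cuspidal automorphic
representation of $\GL_n(\mathbf A_F)$, and let $v$ be any place of $F$ above
$p$. Then $r_\iota(\pi)|_{G_{F_v}}$ is potentially semistable, with
$\tau$-Hodge--Tate weights $\mu_{\tau,i}+\frac{n-1}{2}$, and
\begin{equation*}
 \WD(r_\iota(\pi)|_{G_{F_v}})^{ss}\cong\rec^T(\pi_v)^{ss},\qquad
 \WD(r_\iota(\pi)|_{G_{F_v}})^{F\text{-}ss}\preceq\rec^T(\pi_v).
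\end{equation*}
\end{Th}

\begin{Rem}
The order $\preceq$ is that of \cite[\S2.6]{Hev}. On each isotypic component for
inertia, every power of the monodromy operator on the left has rank at most that
of the same power on the right. So the two Weil--Deligne representations are
isomorphic whenever $\rec^T(\pi_v)$ has trivial monodromy, for example when
$\pi_v$ is supercuspidal. If $\pi_v$ is unramified, then $r_\iota(\pi)$ is
crystalline at $v$, and the characteristic polynomial of Frobenius is the Hecke
polynomial. We do not prove that the monodromy operators agree in general, and
we do not treat torsion classes.
\end{Rem}

\begin{Rem}
The closest earlier result is due to Boxer--Pilloni \cite[\S6.11]{BP}. They
determine the Sen weights of $r_\iota(\pi)$, and they prove Theorem~\ref{main}
when $\pi_v$ is a principal series induced from \emph{pairwise distinct}
characters. For the low weight Siegel forms of Taylor \cite{Tay}, results with a
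similar hypothesis were obtained by Jorza \cite{Jor} and Mok \cite{Mok14}. These
arguments extract one crystalline period from each refinement of $\pi_v$, as in
\cite{Kis}. This gives too few periods if characters repeat or if $\pi_v$ has
monodromy, and a supercuspidal representation has no refinement at all.
Solvable base change creates refinements, but it forgets the inertial type and
part of the action of Frobenius.
\end{Rem}

\begin{Rem}
The conclusion is unaffected by algebraic twists, and by passing to an extension
in which $v$ splits completely. It therefore extends to the odd essentially
self-dual representations over totally real fields considered in \cite{FP}. In
particular it applies, at every prime and every level, to Siegel eigenforms of
genus two, general type and weight $(k,2)$. For $k=2$ these are the forms
expected to correspond to abelian surfaces.
\end{Rem}

Here is the idea of the proof. We replace $\pi$ by
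$\pi\boxplus\chi_1\boxplus\dots\boxplus\chi_{2m}$, where the $\chi_i$ are Hecke
characters of very negative or very positive weight. This descends to a cusp
form $\Pi$ on $U(N)$, with $N=n+2m$. The degree $q$ in which $\Pi$ contributes
to coherent cohomology does not grow with $m$. Let $Q\subset\GL_N$ be the
parabolic subgroup with Levi factor $\GL_n\times\GL_1^{N-n}$. For $m$ large,
every Schubert cell of dimension at most $q$ in the Hodge--Tate flag variety is
fixed pointwise by the factor $\GL_n$. Moreover, a class of degree $q$ is
detected near these cells. We can therefore keep the first block classical, of
arbitrary level, while the other weights vary. This gives the following result
(see Theorem~\ref{approx} for the precise statement).

\begin{Th}\label{rough}
If $\sigma\otimes\xi$ occurs in the Jacquet module $\Jac_Q(\Pi_v)$, then the pair
$(\Pi,\sigma)$ is a $p$-adic limit of pairs $(\Pi_k,\sigma_k)$ of the same kind,
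where the $\Pi_k$ are cuspidal of regular weight and their Hodge--Tate weights
are bounded below.
\end{Th}

We apply it with $\sigma=\pi_v$. The first block then carries the smooth
representation $\pi_v$ together with the weights of $n$ of the characters
$\chi_i$. The repeated weights of $\pi$ lie outside that block, where they can be
pulled apart. The $n$ potentially semistable periods attached to $\sigma_k$
survive in the limit, and their Frobenius eigenvalues show that they belong to
$r_\iota(\pi)$.

\begin{Rem}
The local cohomology groups in \S\ref{s3} are a parabolic variant of those of
\cite{BP}. The use of interior classes to obtain torsion-free families also
comes from there. Following the Bernstein centre of a Levi block through a
congruence is the strategy of \cite{Hev} in the ordinary setting. Critical
refinements of lifts to larger unitary groups were used by
Bella\"iche--Chenevier \cite{BC} to construct Selmer classes.
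Proposition~\ref{periods} is a variant of a theorem of Liu \cite{Liu}. Like the
construction of $r_\iota(\pi)$, our proof uses Mok's endoscopic classification
\cite{Mok15}, whose remaining inputs are supplied by \cite{AGIKMS} and the
preprint \cite{HD}.
\end{Rem}

Section~\ref{s2} recalls the coherent cohomology of unitary Shimura varieties.
Section~\ref{s3} proves the approximation theorem, and Section~\ref{s4} treats
periods in $p$-adic limits. Theorem~\ref{main} is deduced in Section~\ref{s5}.
The appendix proves a vanishing theorem for Banach coefficients.

\section*{Notation and Conventions}

We identify $\Qp$ and $\mathbf C$ through $\iota$, and normalise $|p|=p^{-1}$.
The letter $E$ denotes a finite extension of $\Q_p$, enlarged finitely many times
as needed. The cyclotomic character has Hodge--Tate weight $-1$. Uniformisers
correspond to geometric Frobenius elements, which have degree $1$ in the Weil
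group. For $\GL_n$ we put $\rec^T(\sigma)=\rec(\sigma|\det|^{(1-n)/2})$.
The functor $\Jac_Q$ is the normalised Jacquet functor.

For a $p$-adic representation $\rho$ of the Galois group of a $p$-adic field,
$\WD(\rho)$ is the Weil--Deligne representation attached to
$D_{\mathrm{pst}}(\rho)$. This is a left exact functor. We have
$\dim\WD(\rho)\le\dim\rho$, with equality exactly when $\rho$ is potentially
semistable. For a group scheme $M$ over $\cO_E$, we write $M^\circ$ for the
affinoid group of its integral points. A list of numbers is \emph{free} if it
satisfies no non-trivial linear relation with coefficients in $\{0,\pm1\}$.

\section{Preliminaries}\label{s2}

\subsection{The unitary group and its flag variety}\label{s21}

Until \S\ref{s5}, assume that $F$ contains an imaginary quadratic field $F_0$ in
which $p$ splits. Let $\Phi$ be the set of embeddings $F\hookrightarrow\Qp$
extending a fixed embedding of $F_0$, and let $S$ be the set of places they
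induce. Let $G$ be the restriction of scalars to $\Q$ of the quasi-split unitary
group $U(N)$ for $F/F^+$. Then
\begin{equation*}
 G(\Q_p)=\prod_{w\in S}\GL_N(F_w),\qquad G_E=\prod_{\tau\in\Phi}\GL_N.
\end{equation*}
Put $a=\lceil N/2\rceil$ and $d=|\Phi|a(N-a)$. For neat $K=K^pK_p$, let $X_K$ be
a smooth projective toroidal compactification of the Shimura variety of $G$,
viewed as an adic space over $E$. It has dimension $d$, and we take its boundary
$D$ to have simple normal crossings. Let $X_K^*$ be the minimal
compactification. We choose the Shimura datum so that the Hodge--Tate flag
variety is the product of Grassmannians $\Fl=\prod_\Phi\mathrm{Gr}(a,N)$.

Let $J=(J_\tau)$ be a tuple of $a$-element subsets of $\{1,\dots,N\}$. It
determines a coordinate point $x_J\in\Fl$ and a Segre--Pl\"ucker coordinate
$p_J$. The orbit of $x_J$ under the upper triangular Borel subgroup is a cell of
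dimension
\begin{equation*}
 \ell(J)=\sum_\tau\Bigl(\sum_{j\in J_\tau}j-\sum_{j\le a}j\Bigr).
\end{equation*}
The stabiliser of $x_J$ has Levi factor
$M_J=\prod_\tau\GL(J_\tau)\times\GL(J_\tau^c)$. Put $P=\max_J|p_J|$ and
$P_{>j}=\max_{\ell(J)>j}|p_J|$, and define $P_{\ge j}$ and $P_{\le j}$ similarly.
The chart $\Omega_J=\{p_J\ne0\}$ is an affine space, with unit polydisc
$\Omega_J^\circ=\{|p_J|=P\}$.

\subsection{Coherent cohomology and Galois representations}\label{s22}

An irreducible $G$-equivariant bundle $V$ on $\Fl$ gives an automorphic bundle.
We denote its canonical extension to $X_K$ by $V$ as well, and put
$V'=V^\vee\otimes\Omega^d(\log D)$. Let $\kappa$ be the highest weight of $V$ at
the point with $\ell(J)=0$, and let $\rho_G$ be the half-sum of the positive
roots. Write $\kappa+\rho_G=(A_\tau;B_\tau)_\tau$. Here $A_\tau$ and $B_\tau$ are
subsets of $\frac{N-1}{2}+\Z$ of sizes $a$ and $N-a$. They may intersect, and
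every such collection arises from a unique $V$. Set
\begin{equation}\label{q}
 q=\sum_{\tau\in\Phi}\#\{(\alpha,\beta)\in A_\tau\times B_\tau:\alpha>\beta\}.
\end{equation}
We use three known results.

\begin{enumerate}
\item[(A1)] There is a non-degenerate limit of discrete series $\Pi_\infty(V)$
of $G(\mathbf R)$, in the $L$-packet with parameter
$\bigoplus_{\mu\in A_\tau\sqcup B_\tau}(z/\bar z)^{-\mu}$ at $\tau$, with the
following property. If $\Pi=\Pi_\infty(V)\otimes\Pi_f$ is cuspidal, then $\Pi_f$
embeds in $\varinjlim_KH^q(X_K,V(-D))$, and this copy maps injectively to
$\varinjlim_KH^q(X_K,V)$ \cite{Har}. So each of its non-zero vectors has non-zero
Serre pairing with some class in $H^{d-q}(X_K,V'(-D))$. The factor of
$\Pi_\infty(V)$ at $\tau$ depends only on $(A_\tau,B_\tau)$.

\item[(A2)] The groups $H^i(X_K,V)$ are relative Lie algebra cohomology groups
of the space of automorphic forms \cite{Su}. Only forms with generalised
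infinitesimal character $-(\kappa+\rho_G)$ contribute.

\item[(A3)] Let $\Pi$ be cuspidal on $G$, with regular infinitesimal character
$-\nu$, where $\nu_{\tau,i}\in\frac{N-1}{2}+\Z$. There is a semisimple
representation $r_\iota(\Pi):G_F\to\GL_N(\Qp)$, unramified at the places away
from $p$ where $F/F^+$ and $\Pi$ are unramified. At each split place $w$ it
satisfies $\WD(r_\iota(\Pi)|_{G_{F_w}})^{ss}\cong\rec^T(\Pi_w)^{ss}$. It is de
Rham above $p$, with $\tau$-Hodge--Tate weights $\nu_{\tau,i}+\frac{N-1}{2}$ for
$\tau\in\Phi$. This follows from \cite{Mok15} and the regular conjugate
self-dual case \cite{Car}.
\end{enumerate}

\subsection{The Hodge--Tate period map}\label{s23}

The facts in this paragraph are from \cite[\S4.1]{Sch15} and
\cite[\S\S4.4--4.6]{BP}. The period map
$\pi_{\mathrm{HT}}:X^*_{K^p}\to\Fl$ is $G(\Q_p)$-equivariant, and invariant under
Hecke operators away from $p$. On the toroidal tower, the torsor defining the
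automorphic bundles is equivariantly the pullback of the Levi torsor on $\Fl$,
up to a cyclotomic twist which is harmless for $E$ large. A $K_p$-stable
quasi-compact open $\Omega\subset\Fl$ determines opens $\Omega_K\subset X_K$ and
$\Omega_K^*\subset X_K^*$. There is a basis of \emph{good} affinoids $\Omega$,
for which $\Omega_K^*$ is affinoid when $K_p$ is small. We require a good
affinoid to lie in some $\Omega_J^\circ$. Rational subsets of good affinoids are
good, and so are those $G(\Q_p)$-translates which lie in some $\Omega_J^\circ$.

For $y\in\Omega_J$, let $n_y$ be the element of the unipotent radical opposite to
the stabiliser of $x_J$ with $n_yx_J=y$. Let $\mathsf m(g,y)\in M_J$ be the Levi
component of $n_{gy}^{-1}gn_y$. Note that $\mathsf m(g,y)=g$ for $g\in M_J$.
Suppose that $\Omega\subset\Omega_J^\circ$, and that $H\subset M_J^\circ$ is an
open affinoid subgroup containing $\mathsf m(K_p\times\Omega)$. The $H$-orbit of
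the section $n_y$ descends to a reduction of the torsor to $H$ over $\Omega_K$.
At some deeper level this reduction is trivial on the members of a finite
affinoid covering, since the section can be approximated there. Hence an
analytic representation $\cA$ of $H$ on a Banach space defines a Banach sheaf on
$\Omega_K$, again denoted by $\cA$.

Let $Z\subset\Omega$ be closed and $K_p$-stable, with quasi-compact complement.
We write
\begin{equation*}
 R\Gamma_Z(\Omega,\cA):=R\Gamma_{Z_K}(\Omega_K,\cA(-D)),
\end{equation*}
and similarly for $V$. Thus \emph{this notation always means cuspidal
cohomology}. It does not depend on the cone decomposition, and it is recovered
from any deeper normal level by taking invariants.

\begin{Prop}\label{vanish}
If $\Omega$ is good, then $H^i(\Omega,\cA)=0$ for $i>0$.
\end{Prop}

For the sheaves considered in \cite{BP}, this is the input to their vanishing
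theorems. The appendix gives a proof for every $\cA$. We will also need the
following consequence, whose proof follows \cite[\S4.2]{Sch15}.

\begin{Lemma}\label{move}
Let $Y\subset\Fl$ be a closed subvariety with $\dim Y<i$. Every class in
$H^i(X_K,V(-D))$ vanishes, at some deeper level, over a quasi-compact open
neighbourhood of $Y$.
\end{Lemma}

\begin{proof}
Let $\mathcal S$ be the sheaf $\Omega\mapsto\varinjlim_{K_p}H^0(\Omega,V)$ on
$\Fl$. By Proposition~\ref{vanish}, its cohomology on a quasi-compact open
$\Omega$ is $\varinjlim_{K_p}H^\ast(\Omega,V)$. The adic space $Y$ is the
intersection of its quasi-compact open neighbourhoods. So the colimit over them
in degree $i$ is $H^i(Y,\mathcal S|_Y)$. This is zero, because $Y$ is a spectral
space of Krull dimension less than $i$ \cite{Sche}.
\end{proof}

\subsection{Banach complexes}\label{s24}

We use the formalism of \cite[\S\S2, 5.2, 6.1]{BP}. The complex
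$R\Gamma_Z(\Omega,\cA)$ is computed by the invariants in the fibre of a map of
finite \v Cech complexes at a deeper level. If $\cA$ is an orthonormalisable
module over an affinoid algebra $A$, this is a bounded complex of projective
Banach $A$-modules. We record two properties.

\begin{enumerate}
\item[(B1)] Restriction to a relatively compact pair
$(\Omega,\Omega\setminus Z)$, combined with a compact map of coefficients, is
represented by a compact map. After shrinking $\mathrm{Sp}\,A$ around a given
point, a compact endomorphism has a slope $\le b$ decomposition. It commutes with
base change, and the slope $\le b$ part of the cohomology is finite over $A$.

\item[(B2)] Fix the support conditions and a Hecke correspondence. Consider
coefficients on which the structure group acts isometrically. The Hecke operator
is represented by a chain map whose norm is at most $C$ times the supremum of the
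norms of the given maps on fibres. The constant $C$ does not depend on the
coefficients.
\end{enumerate}

To see (B2), choose all coverings once, so that the torsor is trivial on their
members. The chain map is composed of restrictions, the maps on coefficients,
finite sums, and homotopy inverses for excision and for refinement of coverings
or cones. These inverses are assembled from finitely many continuous contractions
of augmented \v Cech complexes of $\cO(-D)$ on members of the coverings, tensored
with the identity of the coefficient space. Their norms are therefore bounded
independently of that space.

\section{$Q$-finite slope parts in the stable range}\label{s3}

\subsection{The approximation theorem}

Fix $n\ge1$ and $v\in S$. Let $Q=L\ltimes N_Q\subset G_{\Q_p}$ be the standard
parabolic subgroup with Levi factor $\GL_n\times\GL_1^{N-n}$ at each $w\in S$.
Let $V$, $(A_\tau,B_\tau)$ and $q$ be as in \S\ref{s22}.

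\begin{Th}\label{approx}
Assume the following.
\begin{enumerate}
\item We have $q\le a-n$.
\item For some $\tau_1\ne\tau_2$ in $\Phi$, the $n$ smallest elements of
$A_{\tau_1}$ and the $n$ smallest elements of $A_{\tau_2}$ together form a free
list.
\end{enumerate}
Let $\Pi=\Pi_\infty(V)\otimes\Pi_f$ be cuspidal, with $\Jac_Q(\Pi_p)\neq0$. Let
$\sigma\otimes\xi$ be an irreducible subquotient of $\Jac_Q(\Pi_v)$, where
$\sigma$ is a representation of $\GL_n(F_v)$. Then, for all large $k$, there are
cuspidal representations $\Pi_k$ of $G$ and irreducible subquotients
$\sigma_k\otimes\xi_k$ of $\Jac_Q(\Pi_{k,v})$ with the following properties.
\begin{enumerate}
\item[(a)] The infinitesimal character of $\Pi_k$ is regular and equals
$-(\nu+p^k\lambda)$. Here $\nu_\tau$ is an ordering of $A_\tau\sqcup B_\tau$, and
$\lambda$ is a fixed tuple of non-negative integers.
\item[(b)] The $\Pi_k$ are unramified outside a fixed finite set $\Sigma$. Their
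Hecke eigenvalues at split places outside $\Sigma$ lie in a fixed finite
extension of $\Q_p$ and converge to those of $\Pi$.
\item[(c)] The $\sigma_k$ have non-zero vectors fixed by one compact open
subgroup. The scalar by which any element of the Bernstein centre acts on
$\sigma_k$ converges to the scalar by which it acts on $\sigma$.
\end{enumerate}
\end{Th}

We keep these assumptions for the rest of the section.

\subsection{Dynamics near the small cells}

Let $t=\mathrm{diag}(p^{N-\max(i,n)})_{1\le i\le N}\in G(\Q_p)$. Let $\Delta$ be
the monoid generated by $t$ and by the integral matrices in the factor
$\GL_n(F_v)$ of $L(\Q_p)$. Let $N^0$ be the group of integral points of $N_Q$.
Then $\delta N^0\delta^{-1}\subset N^0$ for $\delta\in\Delta$.

Up to a common scalar, $t$ multiplies $p_J$ by $p^{-\mathrm{wt}(J)}$, where
\begin{equation*}
 \mathrm{wt}(J)=\sum_\tau\Bigl(\sum_{j\in J_\tau}\max(j,n)
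 -\sum_{j\le a}\max(j,n)\Bigr).
\end{equation*}
If every $J_\tau$ contains $\{1,\dots,n\}$, then $\mathrm{wt}(J)=\ell(J)$.
Otherwise, for some $\tau$ the $i$th element of $J_\tau$ exceeds $i$ for all
$n\le i\le a$, and so $\ell(J)\ge\mathrm{wt}(J)\ge a-n+1>q$. Two facts follow.
If $\ell(J)\le q$, then every $J_\tau$ contains $\{1,\dots,n\}$, so that
$L\subset M_J$. Moreover,
\begin{equation}\label{flow}
 \frac{P_{>j}}{P_{\le j}}(ty)\ \ge\ p\cdot\frac{P_{>j}}{P_{\le j}}(y)
 \qquad(j\le q).
\end{equation}

Let $\ell(I)=q$. The standard coordinates on $\Omega_I$ are $x_{\tau,ji}$, with
$i\in I_\tau$ and $j\notin I_\tau$. Write $x'$ for the $q$ coordinates with
$j<i$, and $x''$ for the other $d-q$. Each coordinate is of the form
$\pm p_J/p_I$, with $\ell(J)<q$ for $x'$ and $\ell(J)>q$ for $x''$. The cell of
$x_I$ is $\{x''=0\}$. The element $t$ multiplies each $x'$ by a positive power of
$p$, and each $x''$ by a negative power.

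For an integer $r\ge4$, define
\begin{gather*}
 \cU=\{P_{>q}\le|p|^rP\},\qquad W=\{P_{>q}<|p|^rP\},\\
 B_I=\{|x'|\le|p|^{r-1},\ |x''|\le|p|^r\},\qquad
 B_I^-=\{|x'|<|p|^{r-1},\ |x''|\le|p|^r\},\\
 T_I=N^0B_I,\qquad Z_I=N^0B_I^-.
\end{gather*}
In the adic space $\Fl$, the set $\cU$ is quasi-compact open and $W\subset\cU$ is
closed. Let $K_p$ be the group of integral matrices lying in $N_Q$ modulo
$p^{r+1}$, and put $K_L=K_p\cap L(\Q_p)$. We take $r$ so large that every $B_I$
is good, and that every irreducible subquotient of $\Jac_Q(\Pi_p)$ has
$K_L$-fixed vectors.

\begin{Lemma}\label{dyn}
\begin{enumerate}
\item The sets $\cU$, $W$, $T_I$, $Z_I$ are $K_p$-stable. The $T_I$ are disjoint
open subsets of $\cU$, and $Z_I$ is closed in $\cU$.
\item For $\delta\in\Delta$ we have $\delta^{-1}\cU\subset\cU$ and
$\delta Z_I\cap\cU\subset Z_I$.
\item For every Banach sheaf $\cA$ on $T_I$ as in \S\ref{s23}, we have
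$H^i_{Z_I}(T_I,\cA)=0$ for $i>q$, and $H^i_{W\cap T_I}(T_I,\cA)=0$ for $i>d-q$.
\item For $\varepsilon>0$ and $k$ large,
\begin{equation*}
 \cU\cap N^0t^k\{P_{\ge q}>\varepsilon P\}\subset\bigcup_IZ_I,\qquad
 t^{-k}\{P_{\le q}>\varepsilon P\}\subset W.
\end{equation*}
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The group $N^0$ preserves $P$ and $P_{>q}$, and the principal congruence
subgroup of level $p^{r+1}$ moves points by at most $|p|^{r+1}$. This gives
stability. On $\Omega_I^\circ$, the functions $p_J/p_I$ with $\ell(J)>q$ generate
the ideal $(x'')$. So $\cU\cap\Omega_I^\circ=\{|x'|\le1,\ |x''|\le|p|^r\}$. This
set contains $T_I$ and reduces into the cell of $x_I$, which gives disjointness.
Finally, $B_I^-$ is cut out in $\cU$ by the closed conditions
$|p_J|<|p|^{r-1}|p_I|$ for $J\ne I$.

(2) For $\delta=t$, the first inclusion is \eqref{flow}. Let
$\delta\in\GL_n(F_v)$ be integral, and put $u=\prod_{\tau|v}\tau(\det\delta)$.
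Then $\delta^{-1}$ multiplies all $p_J$ with $\ell(J)\le q$ by $u^{-1}$. It acts
on the other coordinates by $u^{-1}$ times an integral matrix, because
$\det(\delta)\wedge^j\delta^{-1}$ is integral for all $j$. This proves the first
inclusion. For the second, it suffices to treat $y\in B_I^-$. No
$\delta\in\Delta$ increases $|p_J/p_I|$ when $\ell(J)\le q$. Hence, if
$\delta y\in\cU$, then $P=|p_I|$ at $\delta y$, and $\delta y\in B_I^-$.

(3) The group $N^0$ acts by isometries on $\cU\cap\Omega_I^\circ$. So $T_I$ is a
finite disjoint union of translates of $B_I$, and at a deeper level we may work
on $B_I$. Rescale $x'$ by $p^{1-r}$. Then $Z_I\cap B_I$ is the preimage of a
finite subset of affine $q$-space over the residue field. After enlarging $E$,
this subset is the zero set of $q$ polynomials. Thus $B_I\setminus Z_I$ is a
union of $q$ rational subsets of $B_I$. Likewise, $B_I\setminus W$ is the union
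of the $d-q$ rational subsets on which some coordinate $x''$ has absolute value
$|p|^r$. Now apply Proposition~\ref{vanish}.

(4) The second inclusion follows from \eqref{flow} with $j=q$. For the first, let
$P_{\ge q}(y)>\varepsilon P(y)$ and $t^ky\in\cU$. By \eqref{flow} with $j=q-1$,
we have $P_{\le q-1}<|p|^{r-1}P$ at $t^ky$ once $k$ is large. So $P=|p_I|$ there
for some $I$ with $\ell(I)=q$, and $t^ky\in B_I^-$.
\end{proof}

\subsection{Hecke operators}\label{s33}

Choose a neat $K^p$ with $\Pi_f^{K^p}\ne0$. Let $\Sigma$ be a finite set
containing the places above $p$, outside which $F/F^+$ is unramified and $K^p$ is
hyperspecial.

Let $\delta\in\Delta$. It carries a class on $T_I$ supported in $Z_I$ to a class
on $\delta T_I$ supported in $\delta Z_I$. The set $\delta Z_I$ is closed in
$\delta\cU\supset T_I$. So we can restrict to $T_I\cap\delta T_I$ and extend by
zero to $T_I$. By Lemma~\ref{dyn}(2), the result is supported in $Z_I$. The
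formula
\begin{equation*}
 f\mapsto\sum_{u\in N^0/\delta N^0\delta^{-1}}u\delta f
\end{equation*}
now defines an action of $\Delta$ on the $N^0$-invariants in the colimit over
levels. As in \cite[\S3.1]{Hev}, the part of the Hecke algebra of
$(L(\Q_p),K_L)$ supported on $\Delta K_L$ then acts at level $K_p$. It acts in the
same way on the cohomology of $\Fl$, $\cU$ and $\cU\setminus Z_I$, compatibly with
the exact sequences relating them. Write $U_t$ for the operator attached to $t$.

Let $K_1=K_L\cap\GL_n(F_v)$. Let $\cH$ be the commutative $E$-algebra generated
by $U_t$, the spherical Hecke operators at split places outside $\Sigma$, and the
central elements of the Hecke algebra of $(\GL_n(F_v),K_1)$ with integral
support. Every central element acquires integral support after translation by a
power of the scalar matrix $p$.

By Jacquet's lemma \cite[\S4.1]{Cas}, the part of $\Pi_p^{K_p}$ on which $U_t$ is
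invertible is isomorphic to $\Jac_Q(\Pi_p)^{K_L}$. The isomorphism is Hecke
equivariant up to a fixed power of the modulus character. The same holds for any
admissible representation in place of $\Pi_p$. So $(\Pi,\sigma)$ gives a
character $x:\cH\to E$ which occurs in $\Pi_f^K$ and has $x(U_t)\neq0$. Put
$b=\mathrm{val}_p\,x(U_t)$.

\subsection{A family of coefficients}\label{s34}

Fix $I$ with $\ell(I)=q$. Choose integers $\lambda_{\tau,i}$ with
\begin{equation*}
 0=\lambda_{\tau,1}=\dots=\lambda_{\tau,n}<\lambda_{\tau,n+1}<\dots<\lambda_{\tau,N},
\end{equation*}
such that the non-zero entries at $\tau_1$ and $\tau_2$ together form a free
list. We regard $\lambda$ as a character of $L$. Let $\eta$ be the lowest weight
of the $M_I$-representation $V|_{x_I}$. For an integer $s\ge0$, let $V_s$ be the
bundle whose fibre at $x_I$ has lowest weight $\eta+s\lambda$. The infinitesimal
character attached to $V_s$ is $-(\nu+s\lambda)$, where $\nu_\tau$ lists $A_\tau$
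increasingly along $I_\tau$, and $B_\tau$ increasingly along $I_\tau^c$. In
particular, $\nu_{\tau,1},\dots,\nu_{\tau,n}$ are the smallest elements of
$A_\tau$.

Let $N_I=N_Q\cap M_I$, with opposite group $\overline N_I$. Let
$H_j\subset M_I^\circ$ be the subgroup of elements lying in $N_I$ modulo $p^j$.
Then $H_j=N_I^\circ L_j\overline N_{I,j}$, where the subscript $j$ on the right
denotes the congruence subgroup of level $p^j$. For $y\in T_I$, the element $n_y$
lies in $N_Q$ modulo $p^r$. Hence $\mathsf m(K_p\times T_I)\subset H_r$.

Let $\Lambda$ be the irreducible representation of $L$ of lowest weight $\eta$,
and let $A=E\langle s\rangle$. For $j\ge2$, let $\cA^{(j)}$ be the module of
analytic functions $f:H_j\to\Lambda\otimes A$ with
\begin{equation*}
 f(ulh)=\lambda(l)^s\,l\,f(h)\qquad(u\in N_I^\circ,\ l\in L_j).
\end{equation*}
The group $H_j$ acts by right translation, and $f$ is determined by its
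restriction to the polydisc $\overline N_{I,j}$. We let $\Delta$ act by
$(\delta f)(\bar n)=\delta\,f(\delta^{-1}\bar n\delta)$. Put $\cA=\cA^{(r-1)}$,
and write $\cA_s$ for its fibre at $s$. For integers $s\ge0$, algebraic induction
gives an inclusion $V_s\subset\cA_s$, on which $\delta$ acts as
$\lambda(\delta)^{-s}\delta$. We use this normalisation on $V_s$ from now on. It
does not affect the operators from $\GL_n(F_v)$, since $\lambda$ is trivial on
that group.

Let $\cD\subset\mathrm{Hom}_A(\cA,A)$ be the closed span of the Taylor
coefficients at the origin. The group $H_r$ moves the origin only inside the
smaller polydisc $\overline N_{I,r}$. So $\cD$ is an analytic representation of
$H_r$. Specialising at $s=0$ and restricting to $V$ gives a surjection
$\cD\to V^\vee$.

\begin{Lemma}\label{compact}
The operator $U_t$ is compact on $R\Gamma(\cU,V_s)$, on
$R\Gamma_{Z_I}(T_I,V_s)$ and on $R\Gamma_{Z_I}(T_I,\cA)$.
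\end{Lemma}

\begin{proof}
On the first complex, $U_t$ factors through the cohomology of
$\{P_{>q}\le|p|^{r-1}P\}$, by \eqref{flow}. For the other two, put
\begin{equation*}
 T^\sharp=\{|x'|\le1,\ |x''|\le|p|^{r-1}\},\qquad
 Z^\sharp=N^0\{|x'|<|p|^r,\ |x''|\le|p|^{r-1}\}.
\end{equation*}
We have $T^\sharp\subset t\cU$ and $tZ_I\cap T^\sharp\subset Z^\sharp$. Also $t$
maps $\cA$ into $\cA^{(r-2)}$. So $U_t$ factors through
$R\Gamma_{Z^\sharp}(T^\sharp,\cA^{(r-2)})$, and similarly for $V_s$. The pair
$(T_I,T_I\setminus Z_I)$ is relatively compact in
$(T^\sharp,T^\sharp\setminus Z^\sharp)$, and the restriction
$\cA^{(r-2)}\to\cA$ is compact. Now use (B1).
\end{proof}

\subsection{Classicality}

\begin{Prop}\label{classical}
For all large integers $s$, every character of $\cH$ occurring in
$H^q_{Z_I}(T_I,\cA_s)^{\le b}$ occurs in $H^q(X_K,V_s(-D))$.
\end{Prop}

\begin{proof}
Consider the $\cH$-equivariant maps
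\begin{equation*}
 R\Gamma_{Z_I}(T_I,\cA_s)\leftarrow R\Gamma_{Z_I}(T_I,V_s)\rightarrow
 R\Gamma(\cU,V_s)\leftarrow R\Gamma(\Fl,V_s).
\end{equation*}
Up to shift, their cones are
\begin{equation*}
 R\Gamma_{Z_I}(T_I,\cA_s/V_s),\qquad R\Gamma(\cU\setminus Z_I,V_s),\qquad
 R\Gamma_{\Fl\setminus\cU}(\Fl\setminus W,V_s).
\end{equation*}
We show that on each cone a fixed power of $U_t$ is represented by a map of norm
$O(|p|^s)$. For $s$ large, $U_t-\alpha$ is then invertible on the cohomology of
the cones whenever $\mathrm{val}_p(\alpha)\le b$, and the proposition follows. By
(B2), it is enough to bound norms on fibres. Below, $C$ denotes constants
independent of $s$.

The polynomials in $\cA_s$ form a dual parabolic Verma module for $M_I$, with
socle $V_s$. If $\beta$ is a simple root of $M_I$ not in $L$, then
$|\langle\eta+s\lambda,\beta^\vee\rangle|\ge s$ and $|\beta(t)|\le|p|$. By the
first step of the BGG resolution, every weight of $\cA_s/V_s$ is obtained from
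$\eta+s\lambda$ by adding $s\beta$, for such a $\beta$, and further positive
roots. So $t$ has norm at most $C|p|^s$ on $\cA_s/V_s$.

For the other two cones, give $V_s$ the norm defined by a $G^\circ$-equivariant
lattice. The fibre $V_s|_{x_I}$ is a constituent of the tensor product of
$V|_{x_I}$ with the representation of lowest weight $\lambda$. The function
$w\mapsto\mathrm{val}_p((w\lambda)(t))$ on the Weyl group of $G_E$ is minimal
exactly when $w\lambda=\lambda$, and every such $w$ fixes $I$. For rational
$\theta\ge0$, define $t^\theta$ using roots of $p$. It follows that the
normalised $t^\theta$ has norm at most $C^\theta$ on $V_s|_{x_I}$, and at most
$C^\theta|p|^{s\theta}$ on $V_s|_{x_J}$ for $J\ne I$. The section $n_y$
trivialises $V_s$ isometrically over $\Omega_J^\circ$, and
$\mathsf m(t^\theta,y)=t^\theta$. So the same bound holds for
$t^\theta:V_s|_y\to V_s|_{t^\theta y}$ whenever both points lie in
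$\Omega_J^\circ$.

Put $k=2r+6$, and let $y$ be a classical point. The function $\log|p_J(t^\theta y)|$
is affine in $\theta$. So $[0,k]$ is a finite union of intervals with rational
endpoints, on each of which $t^\theta y$ stays in one $\Omega_J^\circ$. The set
of $\theta$ with $t^\theta y\in\Omega_I^\circ$ is itself an interval. If its
length is at most $k-1$, then $t^k$ has norm at most $C^k|p|^s$ at $y$. Otherwise
it contains $[1,k-1]$. Every coordinate on $\Omega_I$ is scaled by a non-zero
power of $p$ under $t$. So in this case all coordinates of $t^{k/2}y$ have
absolute value at most $|p|^{r+2}$, and $t^{k/2}y\in Z_I\cap W$.

By Lemma~\ref{dyn}(2), this cannot happen if $t^ky\in\cU\setminus Z_I$. By
\eqref{flow}, it cannot happen if $y\notin W$. These are the points at which
$t^k$ enters the definition of $U_t^k$ on the second and third cone,
respectively.
\end{proof}

\begin{Lemma}\label{cusp}
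For all large integers $s$, the weight $\nu+s\lambda$ is regular, and
$H^q(X_K,V_s(-D))$ is a direct sum of spaces $(\Pi'_f)^K$, with $\Pi'$ cuspidal
of infinitesimal character $-(\nu+s\lambda)$.
\end{Lemma}

\begin{proof}
Regularity is clear. By Serre duality and (A2), it suffices to show that every
automorphic form with generalised infinitesimal character $\pm(\nu+s\lambda)$ is
cuspidal. Suppose such a form has a non-zero constant term along a parabolic
subgroup with Levi factor $\GL_{j/F}\times U(N-2j)$. The centre of $\GL_{j/F}$
then gives a Hecke character of $F$. By the unit theorem, its weight is the same
at all infinite places. At $\tau$, this weight is the sum of $j$ entries of
$\nu_\tau+s\lambda_\tau$ minus the sum of $j$ other entries. So the entries of
$\nu+s\lambda$ at $\tau_1$ and $\tau_2$ satisfy a non-trivial relation with
coefficients in $\{0,\pm1\}$. If it involves an index $i>n$, it fails for large
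$s$ by the choice of $\lambda$. If not, it contradicts assumption (2).
\end{proof}

\subsection{Proof of Theorem~\ref{approx}}

\emph{Step 1: localising the Serre pairing.} By (A1), there are an
$x$-eigenvector $c\in H^q(X_K,V(-D))$ and a class $c'\in H^{d-q}(X_K,V'(-D))$
with $\langle c,c'\rangle\ne0$. We normalise the pairing to be compatible with
change of level, so that it is $G(\Q_p)$-invariant.

The subvariety $\{P_{\ge q}=0\}$ is a union of Schubert cells of dimension less
than $q$. The subvariety $\{P_{\le q}=0\}$ is a union of opposite Schubert cells
of dimension less than $d-q$. By Lemma~\ref{move}, at some deeper level and for
some $\varepsilon>0$, the classes $c$ and $c'$ lift to classes supported in
$\{P_{\ge q}>\varepsilon P\}$ and $\{P_{\le q}>\varepsilon P\}$, respectively.

Take $k$ as in Lemma~\ref{dyn}(4). Since $U_t^kc$ is a non-zero multiple of $c$,
the restriction $c|_{\cU}$ lifts to a class supported in $\bigcup_IZ_I$.
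Averaging over $K_p$, we obtain a lift
\begin{equation*}
 (e_I)_I\in\bigoplus_{\ell(I)=q}H^q_{Z_I}(T_I,V).
\end{equation*}
By Lemma~\ref{compact}, we may project to the slope $\le b$ part, and then to the
generalised $x$-eigenspace. So we may assume that each $e_I$ lies there.

Similarly, $t^{-k}c'$ lifts to a class supported in $W$. Let
$c''\in H^{d-q}_W(\Fl,V')$ be the average of this lift over $K_p$. As $c$ and $c'$
are $K_p$-invariant,
\begin{equation*}
 \langle c,c''\rangle=\langle t^kc,c'\rangle
 =[N^0:t^kN^0t^{-k}]^{-1}\langle U_t^kc,c'\rangle\neq0.
\end{equation*}
Since $W\subset\cU$, the left hand side depends only on $c|_\cU$. It equals
$\sum_I\langle e_I,c''\rangle$, where the $I$th term is the trace of a cup
product supported in the closed subset $Z_I\cap W$ of $\Fl$. Choose $I$ with
$\langle e_I,c''\rangle\ne0$, and apply \S\ref{s34} to this $I$.

\emph{Step 2: a torsion-free family.} Replace $A$ by the ring of functions on a
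smaller closed disc around $s=0$, over which there is a slope $\le b$
decomposition. Put $M=H^q_{Z_I}(T_I,\cA)^{\le b}$. This is a finite $A$-module.
By Lemma~\ref{dyn}(3), there is no cohomology in degree $q+1$. So for every $s_0$
in the disc,
\begin{equation}\label{fibre}
 M/(s-s_0)M=H^q_{Z_I}(T_I,\cA_{s_0})^{\le b}.
\end{equation}
The kernel of $\cD\to V^\vee$ is an analytic Banach representation of $H_r$. So
the same lemma shows that $c''|_{T_I}$ lifts to
$H^{d-q}_{W\cap T_I}(T_I,\cD\otimes\Omega^d(\log D))$. Take the cup product with
this lift, apply $\cA\times\cD\to A$, and map
$\Omega^d(\log D)(-2D)$ into $\Omega^d$. The result is supported in $Z_I\cap W$,
so it has a trace. This defines an $A$-linear map
\begin{equation*}
 \mathcal L:M\to H^d(X_K,\Omega^d)\otimes_EA\to A.
\end{equation*}
Modulo $s$, it sends the image of $e_I$ to $\langle e_I,c''\rangle\ne0$. Since
$A$ is a domain, $\mathcal L$ factors through the free module
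$M'=M/M_{\mathrm{tors}}$. Therefore $x$ occurs in $M'/sM'$.

\emph{Step 3: classical points.} Let $\mathbf T$ be the image of
$\cH\otimes_EA$ in $\mathrm{End}_A(M')$. It is finite and flat over $A$, and $x$
is a point of $\mathrm{Sp}\,\mathbf T$ above $s=0$. By flatness, for large $k$
there are points $x_k$ above $s=p^k$ with $x_k\to x$. Their residue fields have
bounded degree, and so they lie in one finite extension of $\Q_p$.

By \eqref{fibre}, Proposition~\ref{classical} and Lemma~\ref{cusp}, the character
$x_k$ occurs in $\Pi_{k,f}^K$ for a cuspidal representation $\Pi_k$ of regular
infinitesimal character $-(\nu+p^k\lambda)$. This gives (a) and (b). Since
$x_k(U_t)\ne0$, Jacquet's lemma gives a subquotient $\sigma_k\otimes\xi_k$ of
$\Jac_Q(\Pi_{k,v})$, with $\sigma_k^{K_1}\ne0$, corresponding to $x_k$. Every
element of the Bernstein centre acts on it through a quotient of an element of
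$\cH$ by a power of the operator attached to $p\in\GL_n(F_v)$. That operator is
non-zero at $x$. This gives (c). \qed

\section{Semistable periods in $p$-adic limits}\label{s4}

\begin{Prop}\label{periods}
Let $K/\Q_p$ be finite, and let $\rho_k:G_K\to\GL_N(\cO_E)$ converge uniformly to
$\rho$. Assume that the $\rho_k$ are de Rham, with Hodge--Tate weights bounded
below independently of $k$. Let $R_k\subset\WD(\rho_k)^{ss}$ be
subrepresentations, all trivial on one open subgroup of inertia. Let
$\gamma\in W_K$ have positive degree. If $e$ eigenvalues of $R_k(\gamma)$,
counted with multiplicity, converge to $\alpha\ne0$, then the generalised
$\alpha$-eigenspace of $\gamma$ on $\WD(\rho)$ has dimension at least $e$.
\end{Prop}

\begin{proof}
After a Tate twist, all weights are non-negative. Choose an open subgroup of
inertia, normal in $W_K$, on which all $R_k$ are trivial. Together with $\gamma$
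it generates the Weil group of a finite extension of $K$, and we replace $K$ by
that extension. Let $K_0$ be its maximal unramified subfield, of degree $f$. The
inertia invariants of $\WD$ are now a component of $D_{\mathrm{st}}$, on which
$\gamma$ acts as $\varphi^f$.

Let $\Theta_k$ be the monic polynomial whose roots are the $e$ given eigenvalues.
It divides the characteristic polynomial of $\gamma$ on the inertia invariants.
So the kernel of $\Theta_k(\varphi^f)$ on $D_{\mathrm{st}}(\rho_k)$ has dimension
at least $ef$ over $\Qp$. We must prove the same for $\rho$ and
$\Theta_\infty=(X-\alpha)^e$.

Consider the product of the generic fibre of the framed deformation space of
$\bar\rho$ with the space of monic polynomials $\Theta$ of degree $e$ with
$\Theta(0)\ne0$. Let $\mathrm{Sp}\,B$ be an affinoid neighbourhood of
$(\rho,\Theta_\infty)$ in it. Write $\mathsf N$ for monodromy operators. Let
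$\mathcal M$ be the $(\varphi,\mathsf N)$-module over $K_0\otimes B$ generated by
one vector $u$, with relations $\Theta(\varphi^f)u=0$ and $\mathsf N^Nu=0$. It is
finite free, and $\varphi$ is bijective on it. Let $\mathcal R$ be the Robba ring
of $K$ with coefficients in $B$. Then
$\mathbf D=(\mathcal M\otimes\mathcal R[\log])^{\mathsf N=0}$ is a
$(\varphi,\Gamma)$-module. At a point $y$, we have
\begin{equation*}
 H^0(\mathbf D_y^\vee\otimes D_{\mathrm{rig}}(\rho_y))
 =\{u\in D_{\mathrm{rig}}(\rho_y)[\log]^\Gamma:\Theta_y(\varphi^f)u=0\}.
\end{equation*}
By \cite[\S3]{Ber}, the space $D_{\mathrm{rig}}(\rho_y)[\log]^\Gamma$ is
contained in $D_{\mathrm{st}}(\rho_y)$. Equality holds if $\rho_y$ is semistable
with non-negative weights, and hence, by Galois descent, if it is de Rham with
non-negative weights.

By \cite[\S4.4]{KPX}, the cohomology of a family of $(\varphi,\Gamma)$-modules is
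a perfect complex whose formation commutes with base change. So the locus where
the displayed space has dimension at least $ef$ is Zariski closed. It contains
$(\rho_k,\Theta_k)$ for large $k$, and therefore contains $(\rho,\Theta_\infty)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s5}

\subsection{A base change}

Choose an imaginary quadratic field $F_0$ and then a real quadratic field $F_1$,
with $p$ split in both. Require each to ramify at a prime where all the earlier
data are unramified. The two successive quadratic base changes of $\pi$ to
$FF_0F_1$ are then cuspidal, weakly regular and conjugate self-dual. They are
also odd. Indeed, at each step the new partial Asai $L$-function is the product
of the old one and a quadratic twist of it, and the twist does not vanish at
$s=1$ \cite{Sha}. As $v$ splits completely, we may replace $F$ by $FF_0F_1$.

We are now in the setting of \S\ref{s21}, and we choose $\Phi$ so that $v\in S$.
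We have $|\Phi|\ge4$. The non-trivial automorphism of $F_1$ induces an involution
$\tau\mapsto\tau'$ of $\Phi$ without fixed points, and $\mu_{\tau'}=\mu_\tau$.

\subsection{An endoscopic lift}

Sort the numbers $\mu_{\tau,i}$ and distribute them alternately into sets
$A_\tau^0$ and $B_\tau^0$, of sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$.
By weak regularity, neither receives the same number twice. Let $q$ be given by
\eqref{q} for these sets. Put $m=q+n$ and $N=n+2m$.

For $1\le i\le2m$, choose $k_{\tau,i}=k_{\tau',i}\in\frac{n-1}{2}+\Z$, distinct
for each $\tau$, negative for $i\le m$ and positive for $i>m$. We take their
absolute values very large in terms of $\pi$ and $m$. Set
\begin{equation*}
 A_\tau=A_\tau^0\cup\{k_{\tau,i}:i\le m\},\qquad
 B_\tau=B_\tau^0\cup\{k_{\tau,i}:i>m\}.
\end{equation*}
The new numbers do not contribute to \eqref{q}. So $q$ is unchanged, and
$q\le a-n$. We can also arrange assumption (2) of Theorem~\ref{approx}, taking
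$\tau_2\notin\{\tau_1,\tau_1'\}$. Let $V$ be the corresponding bundle.

Choose Hecke characters $\chi_i$ of $F$ with
$\chi_{i,\tau}=(z/\bar z)^{-k_{\tau,i}}$ for $\tau\in\Phi$, whose restriction to
$\mathbf A_{F^+}^\times$ is the $(N-1)$st power of the quadratic character of
$F/F^+$. They exist because the two conditions agree on $\mathbf R^\times$, and
because $U(1)$ has automorphic characters of every infinity type.

\begin{Lemma}
There is a cuspidal representation $\Pi=\Pi_\infty(V)\otimes\Pi_f$ of $G$ such
that $\Pi_w=\pi_w\times\chi_{1,w}\times\dots\times\chi_{2m,w}$ at every split
place $w$.
\end{Lemma}

\begin{proof}
Since $\pi$ is odd and $N\equiv n\pmod2$, the sum
$\psi=\pi\boxplus\chi_1\boxplus\dots\boxplus\chi_{2m}$ is a generic discrete
parameter for $U(N)$. By \cite[Theorem 2.5.2]{Mok15}, a member of its global
packet occurs in the discrete spectrum if the product of its local characters is
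trivial on the component group of $\psi$. At each finite place, take a member
with trivial character, unramified almost everywhere. At infinity, take
$\Pi_\infty(V)$.

Choose a Whittaker datum obtained by base change from $\Q$, using the unitary
group of $F_0$. The groups, Whittaker data, summands of the parameter and chosen
representations at $\tau$ and $\tau'$ are then identical. The two local
characters are equal and have order at most $2$, so they cancel. Thus $\Pi$ is
discrete. It is cuspidal because $\Pi_\infty(V)$ is tempered \cite{Wal}.
\end{proof}

\subsection{The end of the proof}

Apply Theorem~\ref{approx} to $\Pi$, with $\sigma=\pi_v$. Let
$\rho_k=r_\iota(\Pi_k)$ be given by (A3). By (b) and the Chebotarev density
theorem, the characteristic polynomials of all the $\rho_k$ have coefficients in
one finite extension of $\Q_p$. So, after enlarging $E$, we may conjugate all of
them into $\GL_N(\cO_E)$. They are unramified outside $\Sigma$, so there are only
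finitely many possible reductions modulo each power of $p$. Passing to a
subsequence, we may assume that they converge uniformly to a representation
$\rho$. By (b) again,
\begin{equation}\label{limit}
 \rho^{ss}\cong r_\iota(\pi)(-m)\oplus\psi_1\oplus\dots\oplus\psi_{2m},
\end{equation}
where $\psi_i$ is the $p$-adic character attached to $\chi_i|\cdot|^{(1-N)/2}$.
From now on we restrict these representations to $G_{F_v}$.

Put $R_k=\rec(\sigma_k|\det|^{(1-N)/2})^{ss}$ and
$R=\rec(\pi_v|\det|^{(1-N)/2})^{ss}$. The supercuspidal support of $\Pi_{k,v}$
contains that of $\sigma_k$. So $R_k\subset\WD(\rho_k)^{ss}$, by (A3). By (c),
the $\sigma_k$ lie in finitely many Bernstein components, and hence the $R_k$ are
trivial on one open subgroup of inertia. For $\gamma\in W_{F_v}$, the trace of
$\gamma$ on the Langlands parameter is given by an element of the Bernstein
centre \cite[Proposition 3.11]{Che}. So the characteristic polynomial of
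$R_k(\gamma)$ converges to that of $R(\gamma)$. By (a), the Hodge--Tate weights
of the $\rho_k$ are bounded below.

Let $\gamma$ have positive degree, and let $\alpha$ be an eigenvalue of
$R(\gamma)$ of multiplicity $e$. By Proposition~\ref{periods}, $\alpha$ has
multiplicity at least $e$ on $\WD(\rho)$. By left exactness, the same holds on
$\WD$ of the right hand side of \eqref{limit}.

The characters $\psi_i$ do not contribute to this multiplicity. Indeed,
$\mathrm{val}_p(\alpha)/\deg\gamma$ lies in a finite set depending only on
$\pi_v$ and $m$. By weak admissibility, the corresponding ratio for $\WD(\psi_i)$
is a fixed positive multiple of $\sum_{\tau|v}(k_{\tau,i}+\frac{N-1}{2})$. This
lies outside the finite set, because the $|k_{\tau,i}|$ are large.

So every eigenvalue of $R(\gamma)$ occurs on $\WD(r_\iota(\pi)(-m))$ with at
least the same multiplicity. Both $R$ and $r_\iota(\pi)$ have dimension $n$.
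Hence $r_\iota(\pi)$ is potentially semistable at $v$, and $\gamma$ has the same
characteristic polynomial on $\WD(r_\iota(\pi)(-m))$ as on $R$. For any
$\gamma_0\in W_{F_v}$, the traces of $\gamma_0\gamma^j$ on the two representations
satisfy linear recurrences with non-zero roots, and they agree for large $j$. So
they agree for $j=0$. Removing the twist, we get
\begin{equation*}
 \WD(r_\iota(\pi)|_{G_{F_v}})^{ss}\cong\rec^T(\pi_v)^{ss}.
\end{equation*}

The Sen polynomial is analytic in families \cite[\S6.2]{KPX}, and
$\nu+p^k\lambda\to\nu$. So the $\tau$-Sen weights of $\rho$ are the numbers
$\nu_{\tau,i}+\frac{N-1}{2}$. Removing the weights of the $\psi_i$ and the twist
in \eqref{limit} leaves $\mu_{\tau,i}+\frac{n-1}{2}$, as claimed.

The bound on monodromy now follows formally, as in \cite{AHTW}. The monodromy
operators compatible with $\rec^T(\pi_v)^{ss}$ form a vector space. Since $\pi_v$
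is generic, the operator of $\rec^T(\pi_v)$ lies in the open orbit of the
centraliser of $\rec^T(\pi_v)^{ss}$. All the ranks in the definition of $\preceq$
are maximal on that orbit. \qed

\appendix

\section{Cuspidal vanishing with Banach coefficients}

We prove Proposition~\ref{vanish}. Deducing coherent vanishing from a form of
Artin vanishing for $\cO^+/p$ is in the spirit of \cite{Bha}. Exactness of a
complex of $E$-Banach spaces can be tested after completed base change. So we
work over $\mathbf C_p$ and omit Tate twists.

\begin{Lemma}\label{artin}
Let $Y$ be an affinoid of dimension $d$, and let $X\to Y$ be proper and an
isomorphism outside a closed analytic subset $\partial\subset Y$. Let $D$ be the
preimage of $\partial$, and let $j:X\setminus D\hookrightarrow X$. Then
$H^i_{\text{\'et}}(X,j_!\cO^+/p)$ is almost zero for $i>d$.
\end{Lemma}

\begin{proof}
These groups are the relative cohomology of $\cO^+/p$ for the pair $(X,D)$. Up to
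almost isomorphism, they can be computed in the $v$-topology. As a $v$-sheaf, $Y$
is the pushout of $X$ and $\partial$ along $D$. So we may replace $(X,D)$ by
$(Y,\partial)$.

Choose a finite map from $Y$ to a polydisc of dimension $d$, and embed the
polydisc in the torus as a rational subset. Pulling back the perfectoid torus
gives $\Z_p^d$-covers $Y_\infty$ and $\partial_\infty$, finite over an affinoid
perfectoid space. By \cite[Theorem 10.11]{BS}, their diamonds are affinoid
perfectoid. By \cite[Theorem 7.4]{BS}, the map
$\cO^+(Y_\infty)\to\cO^+(\partial_\infty)$ is almost surjective. So the relative
cohomology of $(Y_\infty,\partial_\infty)$ is almost concentrated in degree $0$.
The group $\Z_p^d$ has cohomological dimension $d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{vanish}]
We use descending induction on $i>0$, for all levels and all analytic
representations at once. The claim is clear for $i>d$. We may pass to a deeper
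level. Thus we may assume that $Y=\Omega_K^*$ is affinoid, and that the torsor is
locally trivial on $X=\Omega_K$. We may also assume that its structure group acts
trivially on $\cA^+/p$, where $\cA^+$ is the unit ball. The \'etale sheaf
$\cA^+/p$ is then a direct sum of copies of $\cO^+/p$. By Lemma~\ref{artin} and
derived $p$-completeness, the complex
\begin{equation*}
 \mathcal K=\bigl(R\varprojlim_kR\Gamma_{\text{\'et}}(X,j_!\cA^+/p^k)\bigr)[1/p]
\end{equation*}
has no cohomology above degree $d$.

Let $D^{(0)}=X$, and let $D^{(l)}$ be the disjoint union of the $l$-fold
intersections of components of $D$. Resolving $j_!$ by restrictions to the
$D^{(l)}$ identifies $\mathcal K$ with the total complex of the pro-\'etale
cohomologies of $\widehat\cO\widehat\otimes\cA$ on these smooth spaces. On a
smooth space, the higher direct images of $\widehat\cO$ on the \'etale site are
the sheaves $\Omega^h$ \cite[Proposition 3.23]{Sch13}. This is computed locally by
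strict complexes of Banach spaces, so it remains true after completed tensor
product with $\cA$. Moreover, $\Omega^h_{D^{(\bullet)}}$ is a resolution of
$\Omega^h_X(\log D)(-D)$. We obtain a spectral sequence
\begin{equation*}
 E_2^{i,h}=H^i\bigl(X,\cA\otimes\Omega^h(\log D)(-D)\bigr)
 \Longrightarrow H^{i+h}(\mathcal K).
\end{equation*}

By the Kodaira--Spencer isomorphism, each $\Omega^h(\log D)$ is an automorphic
bundle. So the inductive hypothesis applies to $\cA\otimes\Omega^h(\log D)$, and
it shows that all differentials out of $E^{i,d}$ vanish. No differential enters
the top row. Hence $E_2^{i,d}$ is a subquotient of $H^{i+d}(\mathcal K)=0$.
Applying this to $\cA\otimes\Omega^d(\log D)^{-1}$ gives $H^i(X,\cA(-D))=0$.
\end{proof}

\end{document}
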